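\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\p{\partial}
\def\eps{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\TV}{\operatorname{TV}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Stable Accumulation of Infinitely Many Shocks in Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schaeffer proved that generic smooth data for a convex scalar conservation law produce locally finitely many shocks. We show that this fails for the 1D nonisentropic Euler equations of an ideal gas, for every adiabatic exponent $\gamma>\frac53$. There is an open set of smooth data, of arbitrarily small total variation, whose entropy solutions contain infinitely many shocks and contact discontinuities accumulating at one point of spacetime. The proof is a renormalization argument: two weak shocks which overtake a third one generate, through their echoes, a smaller copy of the same configuration.
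\end{abstract}

\maketitle

\section{Introduction}

The constructive theory of shocks describes how a smooth compressible flow reaches its first singularity, the {\it pre-shock}, and how a discontinuity grows out of it. One would like to repeat these two steps, resolve the collisions in between, and so describe the entire solution. This is possible only if finitely many such events occur in each bounded region. Special data can always violate this, so the question is whether {\em generic} smooth data give piecewise smooth solutions. For Burgers' equation they do, by a theorem of Schaeffer \cite{Sch}.

We show that for gas dynamics the answer is negative. Three ordinary shocks, each born at a nondegenerate pre-shock, can set off an infinite cascade of shocks which is completed in finite time. The cascade is {\em stable}: it occurs for every sufficiently small $C^4$ perturbation of the data.

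\subsection{The Euler equations}

In the Lagrangian mass coordinate $x$, an ideal gas with adiabatic exponent $\gamma>1$ obeys
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \bigl(\tfrac12u^2+\tfrac{1}{\gamma-1}pv\bigr)_t+(pu)_x=0 .
\end{equation}
Here $v$ is the specific volume, $u$ the velocity and $p$ the pressure. The specific entropy $S$ is defined by $p=e^Sv^{-\gamma}$. We write $U$ for the state of the gas. The wave speeds are $-c,0,c$, where $c=\sqrt{\gamma p/v}$. The corresponding discontinuities are 1-shocks, contact discontinuities ({\it contacts}), and 3-shocks. Away from vacuum, \eqref{euler} is equivalent to the Eulerian system through a bi-Lipschitz change of variables \cite{Wag}, so our results hold in both frames.

\begin{theorem}[\bf Main Result, abbreviated]\label{thm:short}
Let $\gamma>\frac53$. Every constant state with $p,v>0$ has smooth compactly supported perturbations $U_0^*$, of arbitrarily small total variation, with the following property. For all data of small variation which are sufficiently close to $U_0^*$ in $C^4$, the entropy solution of \eqref{euler} contains infinitely many 1-shocks, infinitely many contacts and infinitely many 3-shocks in a compact subset of $\RR\times(0,\infty)$. In particular, Schaeffer's regularity theorem is false for \eqref{euler}.
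\end{theorem}

The full statement is Theorem~\ref{thm:main}. The range $\gamma>\frac53$ contains the monatomic gases in one and two dimensions ($\gamma=3$ and $\gamma=2$). After a shift of the pressure by a constant, it also contains the usual stiffened gas models of water. The restriction is used once, to ensure that a shock overtaking another shock reflects a shock. For $1<\gamma\le\frac53$ it reflects a rarefaction, and we do not decide the question in that range.

\subsection{Prior results}

Entropy solutions of small variation exist globally and are unique \cite{Gli,Bre}. Their discontinuities lie on countably many curves \cite{DiP,BrLe}. For convex scalar laws, generic smooth data give locally finitely many curves \cite{Sch,Daf}, and Dafermos and Geng \cite{DaGe} extended this to a special $2\times2$ system.

The closest earlier work is that of Caravenna and Spinolo \cite{CaSp}. They disproved Schaeffer's theorem for a $3\times3$ system designed by Baiti and Jenssen \cite{BaJe}. As in Jenssen's blowup example \cite{Jen}, two shocks of the middle family approach each other, and waves bounce between them infinitely often. That system has no strictly convex entropy, and the case of gas dynamics remained open. The same trap cannot be built for \eqref{euler}: contacts never approach each other, and a wave which meets a shock from the front is not reflected.

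For the Euler equations, constructive results concern the first singularity and the shock which develops from it. Stable pre-shock formation is studied in \cite{NRSV,ACG}, and structurally stable singularities in \cite{CHS}. Shock development in one space variable is treated in \cite{Leb,Yin,ChLi,BDSV,YiZh}. The outcomes of pairwise wave interactions are classical, and the threshold $\frac53$ goes back to von Neumann; see \cite{CEJ}. To our knowledge, Theorem~\ref{thm:short} is the first counterexample to generic piecewise smoothness for the Euler equations.

\subsection{New Ideas}

\begin{itemize}
\item[1.] We replace reflection between two converging waves by a {\it quadratic} feedback behind a single shock $F$. Each 3-shock which overtakes $F$ leaves a contact and sends a 1-shock backward. When this 1-shock crosses an older contact, it creates a new 3-shock, which in turn overtakes $F$.
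\item[2.] For weak $F$ this feedback stretches time intervals, so it does not produce accumulation by itself. We choose the Mach number of $F$ so that two different echoes return almost, but not exactly, at the same time. They form a contracted copy of the original pair. The condition on the Mach number is open, and this is the source of stability.
\item[3.] The shock strengths decay doubly exponentially, and the rarefactions produced along the way may be much stronger than the shocks we follow. We show that they stay harmless by estimating gradients instead of amplitudes. As a result, only the discontinuities have to be enumerated.
\end{itemize}

\subsection{Riemann variables}

Set
\[
\nu=\tfrac{\gamma-1}{\gamma+1},\qquad m=e^{\frac S{2\gamma}},\qquad h=\tfrac{2\sqrt\gamma}{\gamma-1}\,p^{\frac{\gamma-1}{2\gamma}},\qquad w=u+mh,\qquad z=u-mh .
\]
Then $c$ is a constant multiple of $h^{1/\nu}/m$. With $\p_\pm=\p_t\pm c\,\p_x$, Lipschitz solutions of \eqref{euler} satisfy
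\begin{equation}\label{RV}
\p_+w=h\,\p_+m,\qquad \p_-z=-h\,\p_-m,\qquad m_t=0 .
\end{equation}
The {\it strength} of a shock or rarefaction is the absolute value of the change in $u$ across it. The {\it jump} of a contact is $S_{\rm right}-S_{\rm left}$, and we call the contact {\it positive} if its jump is positive.

\section{Motivation: a model with constant speeds}\label{sec:model}

Fix $0<s<c$, and let $F$ be the line $x=st$. We think of $F$ as a 3-shock, and of $c$ as the sound speed behind it. Put
\begin{equation}\label{kappa}
\kappa=\frac{2s}{c-s},\qquad \lambda=1+\kappa,\qquad \ell=\frac{ct+x}{c+s},\qquad r=\frac{ct-x}{c-s}.
\end{equation}
On $F$ we have $\ell=r=t$. Very weak discontinuities behind $F$ travel with speeds $-c,0,c$. We denote by $L_\ell$ a 1-shock on a line of constant $\ell$, and by $R_r$ a 3-shock on a line of constant $r$. Thus $R_r$ reaches $F$ at time $r$. We denote by $C(\ell_0,r_0)$ a contact born at the point $(\ell_0,r_0)$. It lies on the ray
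\begin{equation}\label{incidence}
r=r_0+\lambda(\ell-\ell_0),\qquad \ell\ge \ell_0 .
\end{equation}
In the model, segments behind $F$ pass through one another, and new ones are created by four rules. These rules will be justified in Lemma~\ref{lem:inter}.
\begin{itemize}
\item[(R1)] When $R_e$ reaches $F$, it ends and emits $L_e$ and a positive contact $C(e,e)$.
\item[(R2)] A 1-shock crossing a positive contact emits a 3-shock.
\item[(R3)] A 1-shock crossing a 3-shock emits a contact, which is positive if the 1-shock is much the stronger.
\item[(R4)] A 3-shock crossing a contact emits a 1-wave. If the contact is positive, this wave is a rarefaction. Rarefactions are not recorded in the model.
\end{itemize}

\subsection{Key example}

Start at $t=0$ with two shocks $R_0$ and $R_1$, the second much weaker than the first. The shock $L_0$ crosses $R_1$ and creates the positive contact $C(0,1)$. Then $L_1$ crosses $C(0,0)$ and $C(0,1)$, and creates $R_\lambda$ and $R_{\lambda+1}$. So the pair repeats with period $\lambda$. In addition, $L_\lambda$ crosses $C(1,1)$ and creates a late echo $R_\mu$, where
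\[
\mu=1+\kappa\lambda .
\]
We arrange for this echo to arrive just after the $N$-th pair. Let $N\ge10$ be an integer, let $\theta=N^{-3}$, and let $\kappa=\kappa_N\in(N,N+1)$ solve
\begin{equation}\label{tune}
(\kappa-N)(\kappa+1)^2=\kappa-\theta .
\end{equation}
Such a root exists by the intermediate value theorem. Set $\chi=(\kappa-N)\lambda$. Then
\[
\mu=N\lambda+1+\chi,\qquad \lambda\chi=\kappa-\theta,\qquad \tfrac34<\chi<1 .
\]
Finally, define
\[
\EE=\{i\lambda,\ i\lambda+1:0\le i\le N\}\cup\{\mu\},\qquad r''=(N+1)\lambda,\qquad r'=r''-\theta,\qquad \Lambda=r''+\tfrac12 .
\]

\subsection{The complete pattern}

\begin{proposition}[\bf A pair produces a closer pair]\label{prop:model}
Let $\kappa=\kappa_N$, start from $R_0,R_1$, and suppose that the contacts $C(i\lambda,i\lambda+1)$ are positive. In the region $\{r\le\Lambda,\ 0\le t<r'\}$ the rules generate exactly the following segments:
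\begin{itemize}
\item[(i)] $R_e$, $L_e$ and $C(e,e)$ for $e\in\EE$, together with $R_{r'}$ and $R_{r''}$;
\item[(ii)] $C(i\lambda,i\lambda+1)$ for $0\le i\le N$; $C(e,\mu)$ for $e\in\EE\cap(\lambda,\mu)$; and $C(\mu,r'')$;
\item[(iii)] at most one more 1-shock, emitted where $R_{r''}$ crosses $C(N\lambda+1,\mu)$.
\end{itemize}
The crossings of a 1-shock with a contact, and the 3-shocks which they emit, are
\begin{equation}\label{parents}
\begin{aligned}
L_{i\lambda+1}\times C(i\lambda,i\lambda)&\to R_{(i+1)\lambda} &&(0\le i\le N),\\
L_{i\lambda+1}\times C(i\lambda,i\lambda+1)&\to R_{(i+1)\lambda+1} &&(0\le i< N),\\
L_\lambda\times C(1,1)&\to R_\mu,\\
L_\mu\times C(N\lambda+1,N\lambda+1)&\to R_{r'} .
\end{aligned}
\end{equation}
At every meeting point exactly two segments arrive (counting $F$), they are transversal, and $r\le r''$.
\end{proposition}

\begin{proof}
We find all meetings between the listed segments.

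Suppose that $L_\ell$, with $\ell\in\EE$, crosses a listed contact $C(\ell_0,r_0)$. Then $\ell_0\in\EE$ and $r_0\ge\ell_0$. The difference $\ell-\ell_0$ is $1$, $\chi$, $1+\chi$, or at least $\kappa$. We compute $r$ from \eqref{incidence}.
\begin{itemize}
\item If $\ell-\ell_0=1$, then $\ell_0=i\lambda$, $r_0\in\{i\lambda,i\lambda+1,\mu\}$, and $r=r_0+\lambda$. The values $r\le\Lambda$ give the first two lines of \eqref{parents}.
\item If $\ell-\ell_0=\chi$, then $\ell_0=N\lambda+1$ and $r_0\in\{N\lambda+1,\mu\}$. So $r=r'$ or $r=r'+\chi>\Lambda$.
\item If $\ell-\ell_0=1+\chi$, then $\ell_0=N\lambda$ and $r\ge r''+\lambda\chi>\Lambda$.
\item If $\ell-\ell_0\ge\kappa$, then either $(\ell_0,\ell)=(1,\lambda)$ and $r=\mu$, or $r\ge\lambda^2=r''+\chi>\Lambda$.
\end{itemize}
This gives \eqref{parents}. All contacts appearing there are positive, so (R2) applies.

A shock $R_r$ born on $L_{\ell_1}$ crosses those $L_e$ for which $\ell_1<e<r$, and $R_1$ crosses $L_0$. By \eqref{parents}, these crossings produce exactly the contacts in (ii).

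By (R4), a further 1-shock can arise only when a 3-shock $R_r$ crosses some $C(e,\mu)$ or $C(\mu,r'')$. The second case would require $r>r''$. In the first case $r\in\{r',r''\}$, and the crossing has $\ell=e+(r-\mu)/\lambda$. For $r=r'$ this is less than $\mu$, so $R_{r'}$ is not yet born. For $r=r''$ it exceeds the birth value $N\lambda+1$ only if $e=N\lambda+1$. This gives (iii). That shock has $\ell=N\lambda+1+(\kappa-\chi)/\lambda$, and after its birth it lies in $r>r''$, where there are no listed 3-shocks. It could cross only contacts with $\ell_0\le N\lambda$, and then $r\ge r''+\kappa-\chi>\Lambda$. So the list is closed.

If three segments arrived at one point behind $F$, a 3-shock would arrive at one of the crossings \eqref{parents}. This is impossible, because the only listed 3-shock with that value of $r$ is born there. Only one segment at a time reaches $F$.
\end{proof}

The pair $(R_0,R_1)$, with delay $1$, has thus produced the pair $(R_{r'},R_{r''})$, with delay $\theta$. We will show that solutions of \eqref{euler} repeat this step indefinitely.

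\section{The result}

\subsection{Local well-posedness}\label{sec:LWP}

Fix a constant state $\bar U$ with $p,v>0$. By scaling we may assume $c(\bar U)=1$. All states below lie in a small neighborhood of $\bar U$. We use two standard results.

\begin{itemize}
\item[(W1)] Data of sufficiently small total variation have a global entropy solution. It has finite speed of propagation and depends continuously on the data in $L^1_{\rm loc}$. In a domain of determinacy, it coincides with any piecewise smooth entropy solution of small variation which has the same data. See \cite{Gli} and \cite[Chapters 7--9]{Bre}.
\item[(W2)] If the data are smooth up to each side of finitely many small jumps, the solution is piecewise smooth for a short time. The shocks, contact and centered rarefactions of the corresponding Riemann solution issue from each jump. A wave of zero strength is replaced by a characteristic across which $U$ is continuous. This structure persists as long as the curves do not meet, the shocks do not vanish, and the first derivatives stay bounded away from the centers of rarefactions. See \cite{LiYu}.
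\end{itemize}

A {\it trapezoid} is a region between two times whose lateral sides are straight and move inward faster than sound. A {\it fan} is the union of the 1-characteristics issuing from the center of a centered 1-rarefaction. The {\it age} of a point of a fan is the time elapsed since its center.

We call $U$ {\it regular} in a trapezoid if the following hold. Its discontinuities form finitely many shock and contact {\it arcs}, which meet only at their endpoints. It has finitely many fans. Between the arcs, $w_x$ and $m_x$ are bounded. The derivative $z_x$ is also bounded, except inside a fan near its center, where it is comparable to the reciprocal of the age. In particular, a regular solution has no centered 3-rarefactions.

\subsection{Assumptions on the initial data}\label{sec:ID}

Let $q(\xi)=\xi^2\exp\bigl(\xi^2/(1-\xi^2)\bigr)$ for $|\xi|<1$, and $q=+\infty$ otherwise. Note that $\xi q'\ge 2q$ on $(-1,1)$. Define
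\[
f=\frac1{1+q}\in C_c^\infty(\RR),\qquad \Phi(\xi)=\int_0^\xi f,\qquad \Psi_{\eps,\tau}(x)=\eps\int_{x/(\eps\tau)}^\infty f .
\]
If $z$ and $m$ are constant, then $c$ solves Burgers' equation. The ramp $\Psi_{\eps,\tau}$ is then a compression wave of amplitude comparable to $\eps$ which breaks at time $\tau$.

On a large compact interval $I$, the datum $U_0^*$ has the same $z$ and $m$ as $\bar U$, and
\begin{equation}\label{data}
c(x,0)=1+\Psi_{\eps,1}(x)+\Psi_{\rho,\tau}(x-\bar x)+\Psi_{\rho^2,\tau}(x-\bar x+\bar g).
\end{equation}
The parameters $\bar x<0$ and $\rho\ll\tau<\bar g\ll\eps\ll1$ are fixed in \S~\ref{sec:pf}. To the left of $I$, the datum returns smoothly and monotonically to $\bar U$. Its total variation is $\OO(\eps)$.

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$, $a=\OO(b)$ for $|a|\lesssim b$, and $a\sim b$ for $a\lesssim b\lesssim a$. Constants depend on $\gamma$ and $\bar U$. In statements about a fixed reference shock $F^*$, they may also depend on $F^*$, and hence on $N$. They never depend on the strengths of the weak waves or on the step of the iteration. Subscripts $-$ and $+$ on a function denote its left and right traces.

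\subsection{Statement of the theorem}

\begin{theorem}[Main Result]\label{thm:main}
Let $\gamma>\frac53$, and let $\delta>0$ be sufficiently small. There exist $U_0^*\in\bar U+C_c^\infty(\RR)$ with $\TV(U_0^*)<\delta/2$, a compact interval $I$, a compact set $\mathcal K\subset\RR\times(0,\infty)$, and $\delta'>0$ with the following property. Suppose that
\[
\TV(U_0)<\delta,\qquad \|U_0-U_0^*\|_{C^4(I)}<\delta' .
\]
Then there are times $t_0<t_1<\cdots\to T_*$, and a 3-shock $F$ of the entropy solution with data $U_0$, defined on $[t_0,T_*)$ and contained in $\mathcal K$, such that:
\begin{itemize}
\item at each time $t_n$, the shock $F$ is overtaken by a 3-shock of strength $\alpha_n>0$, and it emits a 1-shock of strength $\sim\alpha_n$ and a contact of jump $\sim\alpha_n$;
\item $\alpha_{n+1}\le\alpha_n^2$, and $(t_{n+2}-t_{n+1})/(t_{n+1}-t_n)$ converges to a number in $(0,1)$;
\item the states on the two sides of $F$ converge to distinct limits as $t\to T_*$.
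\end{itemize}
\end{theorem}

The data which give locally finitely many shocks are therefore not dense among Schwartz perturbations of $\bar U$. Since \eqref{euler} is invariant under dilations of $(x,t)$, the difference $U_0^*-\bar U$ can be taken small in any given $C^k$ norm. Dilating in the other direction and using finite speed of propagation gives an open subset of $C^4(\TT)$ with the same conclusion. This subset contains real analytic data.

\subsection{Outline of the proof}

In \S~\ref{sec:id} we derive the equations for the gradient and justify the rules (R1)--(R4). In \S~\ref{sec:est} we show that weak waves cannot create unplanned shocks or destroy planned ones. In \S~\ref{sec:form} we prove that each ramp in \eqref{data} turns into exactly one shock, for all nearby data. In \S~\ref{sec:ren} we transfer Proposition~\ref{prop:model} to the Euler equations, and in \S~\ref{sec:pf} we iterate.

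\section{Key identities}\label{sec:id}

\subsection{Differentiated Riemann variables}

Define
\[
A=\frac{w_t}{m\sqrt c},\qquad B=\frac{z_t}{m\sqrt c},\qquad H=\frac{m_x}{m},\qquad k=\frac{\sqrt c}{2\nu h}.
\]
Up to nonzero factors, $A$ and $B$ are the differentiated Riemann variables of \cite{BDSV,NRSV}, and the weight $\sqrt c$ is that of Lax \cite{Lax}. By \eqref{RV}, $w_x=-w_t/c+hm_x$ and $z_x=z_t/c-hm_x$. Hence $|U_x|\sim|A|+|B|+|H|$. Differentiating \eqref{RV} in $t$ gives
\begin{equation}\label{riccati}
\p_+A=kA^2-\tfrac c2HB,\qquad \p_-B=-kB^2+\tfrac c2HA,\qquad H_t=0 .
\end{equation}
We also have
\begin{equation}\label{cx}
c_x=-k(A+B)-cH,\qquad \p_+z=2m\sqrt c\,B-cmhH .
\end{equation}
Let $X(a,t)$ be the flow of $c$, and put $J=X_a$ and $Y=JA$. In the coordinates $(a,t)$,
\begin{equation}\label{lag}
\begin{aligned}
J_t&=-kY-(kB+cH)J,&\qquad JB_t-2cB_a&=-kJB^2+\tfrac c2HY,\\
Y_t&=-(kB+cH)Y-\tfrac c2JHB,& JH_t-cH_a&=0,
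\end{aligned}
\end{equation}
and $U_t$ is a linear combination of $B$ and $H$ with coefficients smooth in $U$.

Where $U$ is only Lipschitz, these equations hold along almost every characteristic. Indeed, the flow $X$ is then bi-Lipschitz. The form $dw-h\,dm=-mc^{-1/2}Y\,da$ has the bounded exterior derivative $dm\wedge dh$. Stokes' theorem gives the equation for $Y$. It also expresses the trace of $A$ on a transversal curve through the tangential derivatives of $w$ and $m$. The form $dz+h\,dm$ plays the same role for $B$. All gradient bounds below are meant almost everywhere.

\subsection{Jump relations}

Consider a 3-shock of speed $s$ and strength $\sigma=u_--u_+$, and let $D$ be the derivative along it. On either side,
\[
Du+mDh=(1-\tfrac sc)w_t,\qquad Du-mDh=(1+\tfrac sc)z_t,\qquad Dm=smH .
\]
The Hugoniot curve has second order contact with the rarefaction curve. Thus $m_+(h_--h_+)-\sigma$ and $m_--m_+$ are both $\sigma^3$ times smooth functions of $(\sigma,U_+)$. Moreover,
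\begin{equation}\label{lax}
c_--s,\ \ s-c_+\;=\;\frac{c_+}{2\nu m_+h_+}\,\sigma+\OO(\sigma^2).
\end{equation}
We differentiate the Hugoniot relations along the shock and use $|DU_+|\lesssim|B_+|+|H_+|+\sigma|A_+|$. This yields
\begin{align}
2D\sigma&=\bigl(1-\tfrac s{c_-}\bigr)(w_t)_-+\bigl(\tfrac s{c_+}-1\bigr)(w_t)_++\OO(\mathcal R),\label{dsigma}\\
|B_--B_+|+|H_--H_+|&\lesssim \mathcal R:=\sigma\bigl(|B_+|+|H_+|\bigr)+\sigma^2\bigl(|A_-|+|A_+|\bigr).\label{jumpshock}
\end{align}
In particular $|D\sigma|\lesssim\sigma\max_\pm|U_x|_\pm$. The relations for 1-shocks follow by reflection.

At a contact of jump $\omega$, the functions $u$ and $h$ are continuous, and so are their time derivatives. Hence
\begin{equation}\label{jumpcontact}
|A_+-A_-|+|B_--B_+|\lesssim|\omega|\bigl(|A_-|+|B_+|\bigr).
\end{equation}
The jump $\omega$ is constant along a contact arc.

\subsection{Interactions}

The signs in the next lemma are classical \cite{CEJ}. We include the proof because we need two-sided bounds.

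\begin{lemma}\label{lem:inter}
Let $\gamma>\frac53$, and fix a sufficiently weak 3-shock $F^*$. The following hold when $\alpha,\beta,|\omega|$ are positive and sufficiently small.
\begin{itemize}
\item[(a)] Let a 3-shock of strength $\alpha$ overtake a 3-shock $F$ whose states are close to those of $F^*$. The outgoing waves are a 1-shock of strength $\sim\alpha$, a positive contact of jump $\sim\alpha$, and a 3-shock whose states are within $\OO(\alpha)$ of those of $F$.
\item[(b)] Let a shock of strength $\beta$ meet a contact of jump $\omega$. Both continue, with strength $\beta(1+\OO(|\omega|))$ and jump $\omega(1+\OO(\beta))$. A wave of strength $\sim\beta|\omega|$ is reflected. If $\omega>0$, a 1-shock reflects a shock and a 3-shock reflects a rarefaction.
\item[(c)] Let a 1-shock of strength $\alpha$ meet a 3-shock of strength $\beta$. Both continue, with strengths $\sim\alpha$ and $\sim\beta$, and they leave a contact of jump $\OO(\alpha\beta)$. If $\beta/\alpha$ is small, this contact is positive and its jump is $\sim\alpha^3\beta$.
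\end{itemize}
\end{lemma}

\begin{proof}
(a) The states behind a 3-shock with a given right state satisfy $u=u_++\mathcal U(p)$ and $S=\mathcal S(p)$, where $\mathcal S'>0$ for $p>p_+$. With $P=p/p_+$, the Rankine--Hugoniot conditions give
\begin{equation}\label{mach}
\frac{s^2}{c^2}=\frac{1+\nu P}{(1+\nu)P},\qquad \mathcal U'(p)=\frac{P+1+2\nu}{2s(P+\nu)},
\end{equation}
where $c$ is the sound speed behind the shock. Therefore
\[
1-(c\,\mathcal U')^2=\frac{(P-1)^2\bigl((3\nu-1)P+4\nu^2\bigr)}{4(1+\nu P)(P+\nu)^2}.
\]
At $P=1$ the last factor in the numerator is $(4\nu-1)(\nu+1)$, which is positive exactly when $\gamma>\frac53$. So $0<c\,\mathcal U'<1$ for weak shocks.

To first order, the incoming shock raises $(u,p)$ by $(\alpha,c\alpha)$, and $dp=-c\,du$ across the outgoing 1-wave. The pressure behind $F$ therefore rises by $2c\alpha/(1+c\,\mathcal U')+\OO(\alpha^2)$. This exceeds $c\alpha$ by an amount $\sim\alpha$, so the 1-wave is a shock of strength $\sim\alpha$. The entropy rises by $\sim\alpha$ on the right of the contact, and by $\OO(\alpha^3)$ on its left.

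(b) The signed outgoing strengths are $C^2$ functions of the incoming ones, and nothing changes if $\beta=0$ or $\omega=0$. This gives the first assertion. It also shows that the reflected wave has signed strength $(C+o(1))\beta\omega$, where $C$ can be computed by linearizing in $\beta$. In linear acoustics, the ratio of the reflected to the incident pressure rise is $(c_2-c_1)/(c_2+c_1)$. Here $c_1$ is the sound speed on the side of incidence, and $c_2$ is that on the other side. At fixed pressure $c$ is proportional to $1/m$. So $C\ne0$, and the signs are as stated.

(c) The first assertion follows as in (b). Let $y_1\sim\alpha$ and $y_3\sim\beta$ be the logarithms of the incoming pressure ratios. Since the pressure is continuous across the contact, the outgoing ones are $y_1-\zeta$ and $y_3-\zeta$ for a single number $\zeta$. This number is a $C^2$ function of $(\alpha,\beta)$ which vanishes on both axes. Let $h_0$ be the value of $h$ ahead of both shocks, and let $h_0+b_1$ and $h_0+b_3$ be its values behind them. Up to third order terms, the final value is $h_0+b_1+b_3$. Since
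\[
(h_0+b_1)(h_0+b_3)-h_0(h_0+b_1+b_3)=b_1b_3 ,
\]
we get $\zeta\sim\alpha\beta$. The entropy rise across a shock is a function $\Sigma(y)$ of its logarithmic pressure ratio alone, and $\Sigma'(y)\sim y^2$. The jump of the contact is
\[
\Sigma(y_1)+\Sigma(y_3-\zeta)-\Sigma(y_3)-\Sigma(y_1-\zeta)=\int_0^\zeta\bigl(\Sigma'(y_1-y)-\Sigma'(y_3-y)\bigr)\,dy .
\]
This is $\sim\alpha^3\beta$ when $\beta/\alpha$ is small.
\end{proof}

\section{Initial estimates}\label{sec:est}

\begin{lemma}[\bf Gradient bound]\label{lem:grad}
There are $C_0,\eps_0>0$, depending only on $\gamma$ and $\bar U$, with the following property. Let $U$ be regular in a trapezoid of diameter at most $T$, with $|U_x|\le K$ on its base away from the jumps. Suppose that:
\begin{itemize}
\item the discontinuities consist of at most one 3-shock $F$ of strength $\le\eps_0$, which runs from the base to the top and meets no fan, and of at most $n$ other arcs of strength or absolute jump $\le\rho$, where $n\ge1$;
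\item there are at most $n$ fans, each of initial strength $\le\rho$;
\item apart from its center, a fan meets the arcs only at ages $\ge d$, where $0<d\le\infty$.
\end{itemize}
Put $K_1=K+n\rho/d$, and assume $n(K_1T+n\rho)\le\eps_0$. Then:
\begin{itemize}
\item[(a)] $|U_x|\le C_0K_1$ outside the fans;
\item[(b)] the oscillation of $U$ on either side of $F$ is at most $C_0n(K_1T+n\rho)$;
\item[(c)] along any shock arc, the strength varies by a factor of at most $\exp\bigl(C_0(K_1+d^{-1})T\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the least constant such that $|A|,|H|\le G$ and $B\ge-G$ everywhere, and $B\le G$ outside the fans. It is finite because $U$ is regular. A characteristic crosses each arc of another family at most once. Traced backward, it never reaches a shock of its own family.

We first consider a fan. Along its characteristics, $\p_-B=-kB^2+\OO(G^2)$. At each arc, \eqref{jumpshock} and \eqref{jumpcontact} show that $B$ is replaced by $(1+\OO(\rho))B+\OO(\rho G)$. Hence
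\begin{equation}\label{fanbound}
B\lesssim \frac1{\text{age}}+G .
\end{equation}
It follows that $|U_x|\lesssim G+d^{-1}$ on both sides of every arc. By \eqref{RV}, $z$ changes by $\OO(GT+n\rho)$ along each characteristic of the fan. The oscillation of $z$ over the whole fan is therefore $\OO(GT+n\rho)$. Now integrate the second identity in \eqref{cx} along a 3-characteristic which crosses the fan. Since $B\ge-G$, we obtain
\begin{equation}\label{fanint}
\int_{\text{fan}}|B|\,dt\lesssim GT+n\rho .
\end{equation}

Next we integrate \eqref{riccati}. Backward 3-characteristics and vertical lines reach the base, and so do backward 1-characteristics outside the fans. Inside a fan we need only the lower bound for $B$, and $B$ is positive near the center. By \eqref{fanint}, the source terms contribute $\OO\bigl(Gn(GT+n\rho)\bigr)$. Crossing $F$ contributes $\OO(\eps_0G)$, and crossing the other arcs contributes $\OO\bigl(n\rho(G+d^{-1})\bigr)$. Thus
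\[
G\lesssim K_1+\bigl(\eps_0+nGT+n^2\rho\bigr)G .
\]
A continuity argument in the final time gives $G\lesssim K_1$ if $\eps_0$ is small. This proves (a). Adding the contributions of the gradient, the arcs and the fans proves (b). Finally, (c) follows from \eqref{dsigma} and \eqref{fanbound}.
\end{proof}

\begin{lemma}[\bf Continuation]\label{lem:cont}
Let $U(\cdot,t_0)$ be Lipschitz on an interval apart from finitely many sufficiently small jumps, whose Riemann solutions contain no 3-rarefaction. Then the entropy solution is regular in a trapezoid over this interval. The arcs and fans are those of the Riemann solutions. The height of the trapezoid is bounded below in terms of the Lipschitz constant and the distances between the jumps and the endpoints.
\end{lemma}

\begin{proof}
By finite speed of propagation we may consider a single jump. Approximate the data by functions which are smooth on each side, have the same traces, and have uniformly bounded Lipschitz constants. Apply (W2). The outgoing waves move apart, so Lemma~\ref{lem:grad} applies with $n=3$ and $d=\infty$ in a trapezoid of uniform size. It bounds the gradients above and the shock strengths below. By \eqref{riccati}, $B\sim(t-t_0)^{-1}$ in the fan for a uniform time. Hence the approximate solutions exist in a common trapezoid, and these bounds pass to the limit. By (W1), the limit is the entropy solution.
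\end{proof}

A regular solution with bounded gradient can therefore be continued until two arcs meet. It can be continued past the meeting if no 3-rarefaction is emitted.

\section{Estimates along the 3-characteristic}\label{sec:form}

The development of a shock from a nondegenerate pre-shock is known in several settings \cite{Leb,Yin,ChLi,BDSV,YiZh}. We need a version which holds on an open set of data and lasts until the whole compression wave has been absorbed.

\begin{proposition}[\bf One ramp gives one shock]\label{prop:form}
There is an absolute constant $T_1\ge3$ such that the following holds for all small $\eps>0$. Let $U_0^\eps$ take values near $\bar U$, with $z$, $m$ and $c-\Psi_{\eps,1}$ constant. Let $I\supset[-4T_1,4T_1]$ be a compact interval, and let $U_0$ be sufficiently close to $U_0^\eps$ in $C^4(I)$. Then, within the domain of determinacy of $I$, the function $U(\cdot,T_1)$ has exactly one jump. This jump is a 3-shock of strength $\sim\eps$, and $|U_x|\lesssim\eps^2$ on both sides of it.
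\end{proposition}

\begin{proof}
We extend $U_0-U_0^\eps$ from $I$ to a small compactly supported function.

{\it Step 1: the pre-shock.} Regard \eqref{lag}, together with the equation for $U_t$, as a closed diagonal system for $(U,J,Y,B,H)$. It is not singular at $J=0$; compare \cite{Ali,NRSV,ACG}. For the datum $U_0^\eps$, its solution is
\[
U=U_0^\eps(a),\qquad B=H=0,\qquad kY=f(a/\eps),\qquad J=1-tf(a/\eps).
\]
Choose a smooth nondecreasing function $\psi$ with values in $[2,3]$, constant for $a\le-2\eps$ and for $a\ge2\eps$, and with $\psi'\gtrsim\eps^{-1}$ on $[-\eps,\eps]$. For the solution above, $J+ct\psi'/\psi$ has a positive lower bound. So $t/\psi(a)$ increases strictly along the three characteristic fields $\p_t$, $J\p_t-2c\p_a$ and $J\p_t-c\p_a$. With this function as time, the system is symmetric hyperbolic. By the usual $H^3$ stability of smooth solutions, the solution for $U_0$ is as close as we like in $C^2$ to the one above, for $0\le t\le2$. While $J>0$ it agrees with the classical solution of \eqref{euler}, which continues as long as $Y/J$, $B$ and $H$ are bounded.

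Now $1-f(\xi)=\xi^2+\OO(\xi^4)$, and $1-f>0$ for $\xi\ne0$. So $J$ first vanishes at a single point $(a_*,T)$ near $(0,1)$, and $J_a=0$ there. We use the label $\xi=(a-a_*)/\eps$ and the time $t'=t-T$. By Taylor's theorem, if $U_0$ is close enough to $U_0^\eps$, then at $t'=0$
\begin{equation}\label{cusp}
J=(1+\OO(\eps))(1-f(\xi)),\qquad kY=f(\xi)+\OO(\eps^2),\qquad |B|+|H|\lesssim\eps^2 .
\end{equation}

{\it Step 2: approximation.} Let $\xi_0>0$ be small. In $U(\cdot,T)$, delete the interval of labels $|\xi|<\xi_0$, and translate the left part to close the gap. Then add constants to $z$ and $m$ on the left so that the jump is an exact 3-shock. These constants are $\OO(\xi_0^3)$, so \eqref{cusp} still holds for $|\xi|\ge\xi_0$. The new data are Lipschitz on both sides of the shock, and they converge to $U(\cdot,T)$ in $L^1_{\rm loc}$ as $\xi_0\to0$. By (W1), it suffices to prove the conclusion for them, uniformly in $\xi_0$.

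Let $\xi_-(t')<0<\xi_+(t')$ be the labels of the characteristics entering the shock. We make the bootstrap assumptions
\begin{equation}\label{boot}
|B|+|H|\le\eps^{3/2},\qquad t'\le\tfrac34\,q(\xi_\pm(t')),\qquad t'\le T_1 .
\end{equation}
Then $U$ has oscillation $\OO(\eps)$. Integrate the first column of \eqref{lag} and use $1-f=qf$. For the labels not yet absorbed, this gives
\begin{equation}\label{JY}
kY=(1+\OO(\eps))f+\OO(\eps^2),\qquad J=(1-f)\Bigl(1-\frac{t'}q+\OO(\eps)\Bigr).
\end{equation}
Here we used that $t'\lesssim1-f$ for such labels. In particular $J\sim1-f$, and
\begin{equation}\label{Abound}
|A|\lesssim(\xi_0^2+t')^{-1}.
\end{equation}

{\it Step 3: the shock.} We have $|s-c_\pm|=\eps J_\pm|\dot\xi_\pm|$. In view of \eqref{lax}, the labels $\xi_\pm$ stay bounded. Let $k_0$ be the initial value of $c/(\nu mh)$ at the shock. From \eqref{dsigma} and \eqref{JY},
\[
k_0\dot\sigma=\eps\sum_\pm\bigl(f(\xi_\pm)+\OO(\eps)\bigr)|\dot\xi_\pm|+\OO(\eps\sigma).
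\]
Initially $k_0\sigma=2\eps\Phi(\xi_0)(1+\OO(\eps))$, by \eqref{cusp}. Hence
\[
k_0\sigma=(1+\OO(\eps))\,\eps\bigl(\Phi(\xi_+)-\Phi(\xi_-)\bigr),
\]
and \eqref{lax} gives
\begin{equation}\label{xiode}
J_\pm|\dot\xi_\pm|=\bigl(\tfrac12+\OO(\eps)\bigr)\bigl(\Phi(\xi_+)-\Phi(\xi_-)\bigr).
\end{equation}

Suppose that $t'=\frac34q(\xi_+)$ at some first time. Then $J_+=(\frac14+\OO(\eps))qf$. Also $\Phi(\xi_+)-\Phi(\xi_-)\ge\xi_+f(\xi_+)$. So \eqref{xiode} and $\xi q'\ge2q$ imply
\[
\tfrac{d}{dt'}q(\xi_+)\ge\bigl(2-\OO(\eps)\bigr)\frac{\xi_+q'}{q}\ge 4-\OO(\eps)>\tfrac43 .
\]
This is impossible at a first time of equality. The same argument applies to $\xi_-$.

Next, \eqref{xiode} gives $\xi_\pm^2|\dot\xi_\pm|\lesssim\xi_+-\xi_-$. Therefore $\xi_+-\xi_-\lesssim\xi_0+\sqrt{t'}$, and \eqref{Abound} yields $\sigma^2|A_\pm|\lesssim\eps^2$. By \eqref{jumpshock}, $B$ and $H$ jump by $\OO(\eps^2)$ at the shock. Along a 1-characteristic,
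\[
\int|A|\,dt\lesssim\int|Y|\,|da|\lesssim\eps .
\]
So \eqref{riccati} gives $|B|+|H|\lesssim\eps^2$, and the bootstrap closes. By \eqref{Abound} and Lemma~\ref{lem:cont}, the solution remains regular, with a single shock, for $t'\le T_1$.

{\it Step 4: absorption.} For $t'\ge1$ we have $q(\xi_\pm)\ge\frac43$ and $J\le2$. By \eqref{xiode}, $|\dot\xi_\pm|$ is then bounded below by an absolute constant. We fix $T_1$ so that this forces $|\xi_\pm|\ge1$ by the time $t'=T_1-2$, and we take $\eps$ small afterwards. At $t=T_1$ all remaining labels have $f=0$. So $|A|\lesssim\eps^2$ by \eqref{JY}, and $\sigma\sim\eps$.
\end{proof}

\section{Renormalization}\label{sec:ren}

By \eqref{mach}, the parameter $\kappa$ of a 3-shock, defined in \eqref{kappa}, depends only on its pressure ratio $P$. For weak shocks, $\kappa\sim(P-1)^{-1}$. Fix a 3-shock $F^*$ near $\bar U$ with $\kappa=\kappa_N$. Let $s$ be its speed and $c$ the sound speed behind it, and put $\Lambda'=4c\Lambda/(c-s)$.

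Let $\delta_0,\eta>0$. We say that $U$ has an {\it $\eta$-seed of size $g$ at $(x_0,t_0)$} if, on the interval $[x_0-\Lambda g,\,x_0+\Lambda'g]$, the function $U(\cdot,t_0)$ has the following properties.
\begin{itemize}
\item It has jumps only at $x_0-g$ and $x_0$, and $|U_x|\le\eta/g$ elsewhere.
\item The jump at $x_0-g$ is a 3-shock of strength $\beta$.
\item The jump at $x_0$ consists of a 3-shock of strength $\alpha$ followed, on its right, by a 3-shock $F$ whose states are within $\delta_0$ of those of $F^*$.
\item $0<\alpha\le\eta^2$ and $0<\beta\le\eta\alpha$.
\end{itemize}

\begin{proposition}[\bf A seed produces a smaller seed]\label{prop:ren}
Let $N$ be sufficiently large, depending on $\gamma$ and $\bar U$. There are $\delta_0,\eta_0,C_1>0$, depending on $F^*$, with the following property. Suppose that $U$ has an $\eta$-seed of size $g$ at $(x_0,t_0)$, where $\eta\le\eta_0$, and that the states of $F$ are within $\delta_0-C_1\eta$ of those of $F^*$. Then $F$ continues to a point $(x_1,t_1)$ at which $U$ has an $\frac\eta2$-seed of size $g_1$, and
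\[
t_1-t_0\sim g,\qquad \tfrac12\theta g\le g_1\le2\theta g,\qquad \alpha'\le\alpha^2 .
\]
Here $\alpha'$ is the strength of the shock overtaking $F$ at time $t_1$. On $[t_0,t_1]$, the states of $F$ change by at most $C_1\eta$.
\end{proposition}

\begin{proof}
Translate and dilate so that $(x_0,t_0)=(0,0)$ and $g=c-s$. The two weak shocks then start at the positions of $R_0$ and $R_1$ in \S~\ref{sec:model}. We work in the trapezoid over $[-\Lambda g,\Lambda'g]$ with the following sides. The right side has speed $-2c$. Along the left side, $r$ decreases linearly from $\Lambda$ at $t=0$ to $\Lambda-\frac14$ at $t=r''$. If $\delta_0$ is small, both sides move inward faster than sound. We stop when the shock corresponding to $R_{r'}$ reaches $F$.

Our bootstrap assumption is that, up to the current time:
\begin{itemize}
\item $U$ is regular, and on each side of $F$ it is within $2\delta_0$ of the corresponding state of $F^*$;
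\item the other discontinuities are those of Proposition~\ref{prop:model}, meeting in the same way, except that the contacts $C(e,\mu)$ and $C(\mu,r'')$ may be absent;
\item fans are created only where a 3-shock crosses a contact;
\item all waves other than $F$ have strength or absolute jump at most $\eta^{3/2}$.
\end{itemize}

{\it Geometry.} All speeds are within $\OO(\delta_0+\eta)$ of their model values. The model is a finite arrangement of segments. Its meetings are binary and transversal, and they stay away from the lateral sides. Segments which do not meet are at a positive distance from each other. Hence, for small $\delta_0$ and $\eta_0$, the meetings of the true arcs occur within $\OO(\delta_0+\eta)$ of the model meetings, and there are no others.

Fans are born behind $F$ and move to the left, so they never meet $F$. Near the center of a fan, the only outgoing arcs are a contact and a 3-shock, and the fan moves away from both. So there is $d>0$, depending only on $F^*$, such that fans meet arcs only at ages $\ge d$. The number of arcs and fans is bounded in terms of $N$.

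{\it Gradients.} Apply Lemma~\ref{lem:grad} with $K=\eta/g$ and $\rho=\eta^{3/2}$. For small $\eta_0$ we have $K_1\le2\eta/g$. Therefore
\begin{equation}\label{gradren}
|U_x|\le 2C_0\eta/g\qquad\text{outside the fans.}
\end{equation}
The oscillation of $U$ on either side of $F$ is at most $C_1\eta$, which improves the first assumption. The strength of each shock varies along each arc by a factor bounded in terms of $F^*$. By Lemma~\ref{lem:inter}, the same is true at each crossing, for shocks and for contacts. So each discontinuity has a fixed strength or jump, up to bounded factors, and none of them disappears.

{\it Strengths.} Let $a_i$ and $b_i$ be the strengths of $R_{i\lambda}$ and $R_{i\lambda+1}$, so that $a_0\sim\alpha$ and $b_0\sim\beta$. By Lemma~\ref{lem:inter}(a), each $R_e$ emits at $F$ a 1-shock and a positive contact of size comparable to its own. Suppose that $b_i/a_i\lesssim\eta$, which holds for $i=0$. By Lemma~\ref{lem:inter}(c), the contact $C(i\lambda,i\lambda+1)$ is positive, with jump $\sim a_i^3b_i$. Lemma~\ref{lem:inter}(b) and \eqref{parents} then give
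\[
a_{i+1}\sim a_ib_i,\qquad b_{i+1}\sim a_i^3b_i^2 .
\]
In particular $b_{i+1}/a_{i+1}\sim a_i^2b_i\lesssim\eta$, so the induction continues. Thus every meeting obeys (R1)--(R4), and the positivity hypothesis of Proposition~\ref{prop:model} holds. No 3-rarefaction is emitted. All waves other than $F$ have size $\OO(\alpha)=\OO(\eta^2)$, which improves the last assumption. By Lemma~\ref{lem:cont}, the solution continues with this structure until $R_{r'}$ reaches $F$. Call this point $(x_1,t_1)$.

{\it The new seed.} At time $t_1$, the shock $R_{r''}$ is at distance $g_1=(\theta+\OO(\delta_0+\eta))g$ behind $F$. So $\frac12\theta g\le g_1\le2\theta g$. We have $\Lambda\le2N^2$ and $\theta=N^{-3}$. Hence, for large $N$, the interval $[x_1-\Lambda g_1,x_1+\Lambda'g_1]$ lies in the trapezoid. In the model, every contact, 1-shock and fan in the region starts at a point with $x\le s\mu$, and none moves to the right. Since $r'-\mu=\kappa\chi$, none of them meets this interval. By \eqref{gradren}, on this interval
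\[
|U_x|\le 2C_0\eta/g\le4C_0\theta\eta/g_1\le\tfrac12\eta/g_1
\]
for large $N$. Here it matters that $C_0$ does not depend on $N$.

It remains to check the strengths. By \eqref{parents}, $R_\mu$ has strength $\sim a_1b_0$. So the strengths of $R_{r'}$ and $R_{r''}$ are
\[
\alpha'\sim a_1b_0b_N,\qquad \beta'\sim a_Nb_N .
\]
Therefore $0<\alpha'\lesssim\alpha^3$, and
\[
0<\frac{\beta'}{\alpha'}\sim\frac{a_N}{a_1b_0}\lesssim\frac{a_2}{a_1b_0}\sim\frac{b_1}{b_0}\sim\alpha^3\beta .
\]
For small $\eta_0$ this gives $\alpha'\le\alpha^2\le(\eta/2)^2$ and $\beta'\le\frac\eta2\alpha'$.
\end{proof}

\section{Proving the theorem}\label{sec:pf}

Put $\bar x=-10T_1$. We choose the remaining parameters in the order $N$, $\eps$, $\eta$, $\bar g$, $\rho$, $\delta'$.

{\it The shock $F^*$.} First consider the datum \eqref{data} without its last two terms, and call its solution $U^\eps$. By Proposition~\ref{prop:form}, at time $T_1$ it has a single shock $F$ of strength $\sim\eps$, and its gradient is $\OO(\eps^2)$. By Lemmas~\ref{lem:grad} and~\ref{lem:cont}, this remains true for $T_1\le t\le C/\eps$, for any fixed $C$ and all small $\eps$.

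The 3-characteristic from $(\bar x,0)$ lies at distance $\sim1$ behind $F$ at time $T_1$. By \eqref{lax} and the gradient bound, it gains on $F$ at a rate $\sim\eps$. So it meets $F$ transversally at a time $t^\eps\sim1/\eps$. Let $\kappa(\eps)\sim1/\eps$ be the parameter of $F$ at that time.

The uniform one-sided Lipschitz bounds and (W1) show that the position and the traces of $F$ depend continuously on $\eps$. So do $t^\eps$ and $\kappa(\eps)$. For every large $N$ there is therefore an $\eps\sim1/N$ with $\kappa(\eps)=\kappa_N$. We fix $N$ so large that Proposition~\ref{prop:ren} applies and that $\TV(U_0^*)=\OO(\eps)$ will be less than $\delta/2$. Let $F^*$ be the shock $F$ of $U^\eps$ at time $t^\eps$. Take $\delta_0,\eta_0,C_1$ from Proposition~\ref{prop:ren}, and fix $\eta\le\eta_0$ with $4C_1\eta\le\delta_0$. Let $I$ be a compact interval whose domain of determinacy contains a neighborhood of $F$ and of the characteristic from $\bar x$, up to time $t^\eps+1$.

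{\it The first seed.} Let $\bar g>0$ be small, put $\tau=\bar g/(10T_1)$, and let $\rho$ be much smaller still. Define $U_0^*$ by \eqref{data}, and let $U_0$ be close to it in $C^4(I)$.

After a dilation by $\tau$, Proposition~\ref{prop:form} applies separately to each of the two small ramps. Points whose domain of dependence contains no ramp see only a small $C^1$ perturbation of a constant. So at time $\tau T_1$ the two ramps have become two 3-shocks, of strengths $\sim\rho$ and $\sim\rho^2$. Around them the gradient is $\OO(\rho^2/\tau)$, which is at most $\eps^2$ for small $\rho$.

Lemmas~\ref{lem:grad} and~\ref{lem:cont} carry these two shocks to time $T_1$, in the region determined by the data on $\{x\le-1\}$. Proposition~\ref{prop:form} describes the region determined by the data on $\{x\ge\bar x+1\}$. At time $T_1$ these two regions overlap. So $U(\cdot,T_1)$ has exactly three jumps, all of them 3-shocks, and its gradient is $\OO(\eps^2)$ elsewhere. The same two lemmas continue the solution, with these bounds, until two shocks meet.

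Now let $\rho$ and $\delta'$ tend to zero, with $\delta'$ small enough for each $\rho$. By (W1), $U$ converges to $U^\eps$ in $L^1_{\rm loc}$. By the Lipschitz bounds, the path and the traces of $F$ converge as well. The two weak shocks converge to the 3-characteristics of $U^\eps$ from $\bar x$ and $\bar x-\bar g$, which stay at distance $\sim\bar g$. So the first meeting is that of the shock of strength $\alpha\sim\rho$ with $F$, at a time $t_0$ close to $t^\eps$. At that time the states of $F$ are within $\delta_0/2$ of those of $F^*$. The shock of strength $\beta\sim\rho^2$ is at a distance $g_0\sim\bar g$ behind.

Choose $\bar g$ so small that the gradient bound $\OO(\eps^2)$ is at most $\eta/g_0$, and that the seed interval lies in the domain of determinacy of $I$. Then choose $\rho$ so small that $\alpha\le\eta^2$ and $\beta\le\eta\alpha$. Finally choose $\delta'$. Every solution in Theorem~\ref{thm:main} then has an $\eta$-seed of size $g_0$ at time $t_0$.

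{\it Iteration.} Apply Proposition~\ref{prop:ren} repeatedly. The states of $F$ change by at most $2^{-n}C_1\eta$ in the $n$-th step, and $\sum_{n\ge0}2^{-n}C_1\eta\le\delta_0/2$. So its hypothesis holds at every step. We obtain $2^{-n}\eta$-seeds of size $g_n\le(2\theta)^ng_0$ at times $t_n$, with
\[
t_{n+1}-t_n\sim g_n,\qquad 0<\alpha_{n+1}\le\alpha_n^2 .
\]
Thus $t_n$ increases to a finite time $T_*=t_0+\OO(\bar g)$, and all these points lie in a compact set independent of $U_0$. Lemma~\ref{lem:inter}(a) gives the 1-shock and the contact emitted at each $t_n$. The states of $F$ converge, and their limits are distinct because $\delta_0$ is small compared with the strength of $F^*$.

Finally, all wave speeds in the $n$-th step converge, as $n\to\infty$, to those determined by the limiting states. The meeting points depend continuously on these speeds. So $g_{n+1}/g_n$ and $(t_{n+1}-t_n)/g_n$ have positive limits. It follows that $(t_{n+2}-t_{n+1})/(t_{n+1}-t_n)$ converges to a number in $[\theta/2,2\theta]$. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:short}. \qed

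\end{document}
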